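\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathsf X}
\newcommand{\sfd}{\mathsf d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\haus}{\mathscr H}
\newcommand{\Leb}{\mathscr L}
\newcommand{\Ptwo}{\mathscr P_2}
\newcommand{\pl}{\mathsf p}
\newcommand{\fa}{\mathsf a}
\newcommand{\fb}{\mathsf b}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MCP}{MCP}
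\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}

\title{Weakly non-collapsed Riemannian MCP spaces are RCD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an infinitesimally Hilbertian space with the measure contraction property $\MCP(K,N)$ is an $\RCD(K,N)$ space as soon as its $N$-dimensional density is finite almost everywhere. Its measure is then a multiple of $\haus^N$. Thus, in the maximal dimension, the directional Bishop--Gromov inequality implies Bochner's inequality, with no smoothness or non-branching assumption.

Along the way we show that every weakly non-collapsed $\MCP(K,N)$ space, Hilbertian or not, is rectifiable and has a unique normed tangent space at almost every point.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main result and some comments}

A lower Ricci bound can be expressed through distance and measure in two ways. The first asks that a set, when contracted to a point along geodesics, lose volume no faster than in the model space. It was discussed by Cheeger and Colding \cite[Appendix 2]{CC}, and formalized by Ohta \cite{Ohta} and Sturm \cite{Sturm} as the \emph{measure contraction property} $\MCP(K,N)$. The second compares volumes along all optimal transports. It gives the condition $\CD(K,N)$ of \cite{LV,Sturm} and, for infinitesimally Hilbertian spaces, the condition $\RCD(K,N)$ of \cite{AGS2,Gigli}, which amounts to Bochner's inequality \cite{EKS}.

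The second condition implies the first \cite{Rajala}, and in general the first is far weaker. The Heisenberg group is infinitesimally Hilbertian and satisfies $\MCP(0,5)$, but it satisfies no $\CD$ condition \cite{Juillet}. The splitting theorem fails for $\MCP(0,N)$ spaces \cite{KR}. In these examples $N$ exceeds the dimension of the space. On a smooth $N$-dimensional Riemannian manifold, by contrast, $\MCP(K,N)$ is equivalent to $\mathrm{Ric}\ge K$ \cite{Ohta,Sturm}.

De Philippis and Gigli \cite{DPG} gave a synthetic meaning to the requirement that the dimension be $N$. Their definition makes sense for $\MCP(K,N)$ spaces, because the Bishop--Gromov inequality guarantees the existence of the density
\[
\theta(y):=\lim_{r\to0^+}\frac{\mm(B_r(y))}{\omega_Nr^N}\in(0,\infty],\qquad \omega_N:=\frac{\pi^{N/2}}{\Gamma(1+N/2)}.
\]

\begin{definition}
An $\MCP(K,N)$ space $(\X,\sfd,\mm)$ is \emph{weakly non-collapsed} if $\theta<\infty$ $\mm$-a.e.
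\end{definition}

This holds in particular if $\mm=\haus^N$, by the standard upper density bound for Hausdorff measures. We are led to the following problem.

\begin{question}\label{q}
Does the equivalence between measure contraction and lower Ricci bounds in the maximal dimension survive without smoothness? That is, is every weakly non-collapsed, infinitesimally Hilbertian $\MCP(K,N)$ space an $\RCD(K,N)$ space?
\end{question}

To our knowledge this was open even for $\mm=\haus^N$. The closest earlier results are of three kinds.
\begin{enumerate}
\item The Jacobian estimates of Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{CMS} pass from contractions to general transports. They rest on the differentiability of the exponential map. E.~Milman's quasi curvature-dimension condition \cite{Milman} also takes such an interpolation inequality as input.
\item Brena, Gigli, Honda and Zhu \cite{BGHZ}, extending \cite{Honda}, proved that a weakly non-collapsed $\RCD(K,N)$ space has $\mm=c\haus^N$. Brena and Gennaioli \cite{BG}, and then Ren \cite{Ren}, proved that a finite-dimensional $\RCD$ space with measure $\haus^n$ is $\RCD(K,n)$. These results assume Bochner's inequality from the start.
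\item Magnabosco, Mondino and Rossi \cite{MMR} proved that non-collapsed $\MCP(K,N)$ spaces are rectifiable, under the extra assumption that the metric tangent is unique almost everywhere.
\end{enumerate}

We answer Question \ref{q} affirmatively.

\begin{theorem}\label{thm:main}
Let $K\in\R$, $N\in(1,\infty)$, and let $(\X,\sfd,\mm)$ be a weakly non-collapsed $\MCP(K,N)$ space. The following are equivalent:
\begin{enumerate}
\item[(i)] $\X$ is infinitesimally Hilbertian;
\item[(ii)] at $\mm$-a.e.\ point some tangent cone is isometric to a Euclidean space;
\item[(iii)] $\X$ is an $\RCD(K,N)$ space and $\mm=c\haus^N$ for some $c\in(0,\infty)$.
\end{enumerate}
\end{theorem}

In particular, non-collapsed $\RCD$ spaces are characterized by volume comparison and Euclidean tangents alone. The first step of the proof does not use Hilbertianity, and it removes the uniqueness assumption from the result of \cite{MMR} quoted above.

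\begin{theorem}\label{thm:rect}
Let $(\X,\sfd,\mm)$ be a weakly non-collapsed $\MCP(K,N)$ space, $N\in(1,\infty)$. Then $N$ is an integer, and $\mm$-almost all of $\X$ is covered by countably many compact sets that are bi-Lipschitz to subsets of $\R^N$. At $\mm$-a.e.\ point the tangent cone is unique, and it is an $N$-dimensional normed space with a multiple of the Lebesgue measure.
\end{theorem}

The Heisenberg group shows that non-collapsing is needed in both theorems. Normed spaces show that (i) is not automatic. We do not prove that a weakly non-collapsed $\MCP(K,N)$ space which is not Hilbertian satisfies $\CD(K,N)$, or that its density is constant.

\subsection{Strategy of the proof}

Consider first a smooth $N$-manifold and $K=0$, and write $c_x:=\frac12\sfd^2(x,\cdot)$. Let $T$ be the optimal map from $\mu=\rho\mm$ to $\nu=\rho_0\mm$, with Kantorovich potential $\phi$. For $x=T(y)$, the form $P:=\mathrm{Hess}(c_x-\phi)(y)$ is non-negative and
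\[
\det P=|\det\nabla_x\nabla_yc|\,|\det\mathrm dT|.
\]
Contraction towards $x$ gives $\Delta c_x\le N$. Contraction towards $y$ gives $|\det\nabla_x\nabla_yc|\ge1$. Therefore, as in \cite{CMS},
\begin{equation}\label{eq:smooth}
N-\Delta\phi\ \ge\ \tr P\ \ge\ N(\det P)^{1/N}\ \ge\ N\Big(\frac{\rho}{\rho_0\circ T}\Big)^{1/N}.
\end{equation}
Integrating against $\mu$ yields the evolution variational inequality for the heat flow, which characterizes $\RCD(0,N)$ spaces. On an $\MCP$ space we have neither the Hessian nor the differential of $T$, so the two middle terms of \eqref{eq:smooth} need a substitute.

We obtain one by smoothing with a kernel, as in \cite{BGHZ}, which builds on \cite{BBG,AHPT,Honda}. There the space is mapped into $L^2$ by the heat kernel, and the flat metric is pulled back to a tensor $g_t$. Two facts about $g_t$ are then compared. One is an exact integration by parts at positive $t$. The other is its behaviour as $t\to0^+$, found by blow-up at almost every point, where the density $\theta$ appears.

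Our argument can be put in a similar form, with a Gaussian kernel adapted to the transport. Let
\[
k_\eps(x,y)=\rho_0(x)\exp\Big(\frac{\alpha_\eps(x)+\phi_\eps(y)-c_x(y)}\eps\Big)
\]
be the kernel of the entropic regularization of the transport problem. Map $y$ to $\sqrt{k_\eps(\cdot,y)}\in L^2(\mm)$, and let $g_\eps$ be the pull-back metric. Formally $4\eps g_\eps\to P$, but the definition of $g_\eps$ involves first derivatives only. We estimate
\[
\mathcal I_\eps:=4\eps\int\tr g_\eps\dd\mu
\]
from both sides.
\begin{itemize}
\item[-] Integration by parts and the Laplacian comparison give $\mathcal I_\eps\le N+\int\langle\nabla\phi_\eps,\nabla\rho\rangle\dd\mm$.
\item[-] For fixed $x$, the law of $y$ under $k_\eps\rho$ has Fisher information about $\mathcal I_\eps/\eps$ on average. A blow-up argument gives a sharp logarithmic Sobolev inequality at scale $\sqrt\eps$, hence an upper bound for the entropy of this law.
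\item[-] For fixed $y$, the vector $\nabla c_x(y)$ has variance $\eps\mathcal I_\eps$ on average. Contraction towards $y$ bounds the distribution of this vector, hence gives a lower bound for the entropy of the law of $x$.
\end{itemize}
The two conditional entropies differ by $\Ent(\mu)-\Ent(\nu)$. Both bounds contain the term $\log(\theta(y)\eps^{N/2})$, precisely because the tangent spaces have dimension $N$. This term cancels, and the integrated form of \eqref{eq:smooth} remains.

Several other ideas are borrowed. Two-sided estimates on the conditional laws of entropic plans were used in Euclidean space by Chewi and Pooladian \cite{CP}. The passage to the evolution variational inequality follows \cite{AGS2}. For Theorem \ref{thm:rect} we combine Cheeger's differentiation theorem \cite{Cheeger} with an observation of Colding and Naber \cite[Section 2]{CN}: when volume ratios are almost constant, distance functions from far points separate nearby points.

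\subsection{Applications}

Measure contraction has been used as a definition of Ricci bounds on Alexandrov spaces, notably by Kuwae and Shioya \cite{KS}. Our first application shows that it agrees with the definition by optimal transport.

\begin{theorem}\label{thm:alex}
Let $n\ge2$. Let $(\X,\sfd)$ be either an $n$-dimensional Alexandrov space, or a connected $n$-manifold with a complete continuous Riemannian metric. Then $(\X,\sfd,\haus^n)$ is $\MCP(K,n)$ if and only if it is $\RCD(K,n)$.
\end{theorem}

The second should be compared with the counterexamples of \cite{KR}.

\begin{theorem}\label{thm:split}
A weakly non-collapsed, infinitesimally Hilbertian $\MCP(0,N)$ space that contains a line splits off a factor $\R$ as a metric measure space.
\end{theorem}

The last one concerns the structure of $\CD$ spaces.

\begin{theorem}\label{thm:cd}
The conclusions of Theorem \ref{thm:rect} hold for every $\CD(K,N)$ space, $N\in(1,\infty)$, with $\theta<\infty$ $\mm$-a.e.
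\end{theorem}

\section{Preliminaries}
We use the following conventions.
\begin{itemize}
\item A metric measure space is complete, separable and geodesic, and its measure is positive and finite on balls. Geodesics are minimizing, have constant speed and are defined on $[0,1]$.
\item $N\in(1,\infty)$ and $\kappa:=K/(N-1)$. The function $s_\kappa$ solves $s''+\kappa s=0$, $s(0)=0$, $s'(0)=1$.
\item $\sfd_x:=\sfd(x,\cdot)$, $c_x:=\sfd_x^2/2$, and $\lip f(y):=\limsup_{z\to y}|f(z)-f(y)|/\sfd(z,y)$.
\item $C$ and $c$ are positive constants that may change from line to line.
\end{itemize}
For $z<\pi^2$ we put
\[
\fa(z):=\sqrt z\cot\sqrt z=1-2\sum_{j\ge1}\frac z{j^2\pi^2-z},\qquad
\fb(z):=\log\frac{\sqrt z}{\sin\sqrt z}=-\sum_{j\ge1}\log\Big(1-\frac z{j^2\pi^2}\Big).
\]
The series show that $\fa$ is concave and $\fb$ is convex. In particular
\begin{equation}\label{eq:ab}
\fa(z)\le1-z/3,\qquad \fb(z)\ge z/6 .
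\end{equation}

\subsection{The measure contraction property}

We use Ohta's definition \cite{Ohta}. Let $\varsigma_t(d):=t\,(s_\kappa(td)/s_\kappa(d))^{N-1}$.

\begin{definition}
$(\X,\sfd,\mm)$ is $\MCP(K,N)$ if the following holds for every $y\in\X$ and every Borel set $A$ with $0<\mm(A)<\infty$, contained in $B_{\pi/\sqrt\kappa}(y)$ if $K>0$. There is a probability measure $\Pi$ on geodesics $\gamma$ starting at $y$ such that $\gamma_1$ has law $\mm|_A/\mm(A)$ and
\begin{equation}\label{eq:mcp}
\mm(A)\int f(\gamma_t)\,\varsigma_t(\sfd(y,\gamma_1))\dd\Pi(\gamma)\le\int f\dd\mm
\end{equation}
for all $t\in[0,1]$ and all Borel $f\ge0$. We call $\Pi$ a \emph{contraction of $A$ to $y$}.
\end{definition}

We recall some consequences from \cite{Ohta}. The ratio
\[
v_r(y):=\frac{\mm(B_r(y))}{N\omega_N\int_0^rs_\kappa^{N-1}}
\]
is non-increasing in $r$, and it tends to $\theta(y)$ as $r\to0^+$. Hence $\X$ is proper, $\mm$ is uniformly doubling at radii $r\le1$, and volumes grow at most exponentially. Also $\mm(B_r(y))\ge cr^N$ for $r\le1$ and $y$ in a bounded set.

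If $K>0$, then $\mathrm{diam}\,\X\le\pi/\sqrt\kappa$. Now $\MCP(K,N)$ implies $\MCP(K',N)$ for $K'<K$, and a space that is $\RCD(K',N)$ for all $K'<K$ is $\RCD(K,N)$. So we may, and do, assume that $\kappa\,(\mathrm{diam}\,\X)^2<\pi^2$ when $K>0$.

By doubling, almost every point of a Borel set $S$ is a density point, and at such a point $y$
\begin{equation}\label{eq:dense}
\sup_{z\in B_r(y)}\sfd(z,S)=o(r).
\end{equation}

Let $g$ be an upper gradient of a continuous function $f$, let $a\ge0$ and $r\le1$. Integrate $g-a$ along a contraction of $B_r(y)$ to $y$ and use $\varsigma_t\ge ct^N$. This gives
\begin{equation}\label{eq:contr}
\int_{B_r(y)}\big(|f-f(y)|-a\sfd_y\big)_+\dd\mm\le Cr\int_0^1t^{-N}\int_{B_{tr}(y)}(g-a)_+\dd\mm\dd t .
\end{equation}
For $a=0$, Fubini's theorem turns this into
\begin{equation}\label{eq:riesz}
\int_{B_r(y)}|f-f(y)|\dd\mm\le Cr^N\int_{B_r(y)}g\,\sfd_y^{1-N}\dd\mm .
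\end{equation}
Similarly, contract $A=B_r(z)$ to a point $y\in A$ and use H\"older's inequality with $p>N$. Writing $f_A$ for the mean of $f$ on $A$, we get
\[
|f(y)-f_A|\le Cr\int_0^1t^{-N/p}\dd t\ \Big(\frac1{\mm(A)}\int_{B_{3r}(z)}g^p\dd\mm\Big)^{1/p}.
\]
So $\X$ supports a local $(1,p)$-Poincar\'e inequality.

\subsection{First order calculus}

Doubling and the Poincar\'e inequality allow us to use the next result. It is due to Cheeger \cite[Theorem 4.38]{Cheeger}, except for the last assertion, which is due to De Philippis, Marchese and Rindler \cite{DMR}.

\begin{theorem}\label{thm:cheeger}
Almost all of $\X$ is covered by countably many \emph{charts} $(U,u)$, where $U$ is Borel and $u:\X\to\R^k$ is Lipschitz, with the following property. For every locally Lipschitz $f$ and a.e.\ $y\in U$ there is a unique covector $Df(y)$ such that
\[
f(z)=f(y)+Df(y)\cdot(u(z)-u(y))+o(\sfd(z,y)).
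\]
Moreover $u_\#(\mm|_U)\ll\Leb^k$.
\end{theorem}

For a.e.\ $y\in U$, the function $\xi\mapsto\|\xi\|^*_y:=\lip(\xi\cdot u)(y)$ is a norm, and $\lip f(y)=\|Df(y)\|_y^*$ whenever $f$ is differentiable at $y$. We denote the dual norm on $\R^k$ by $\|\cdot\|_y$. The set of pairs $(x,y)$ such that $c_x$ is differentiable at $y$ is Borel, and so is $Dc_x(y)$ on this set. By Fubini's theorem,
\begin{equation}\label{eq:fub}
\text{for a.e.\ $y$, the functions $c_x$ and $\sfd_x$ are differentiable at $y$ for a.e.\ $x$.}
\end{equation}

We write $H^{1,2}$ for the Sobolev space and $|\nabla f|$ for the minimal relaxed slope \cite{AGS1}. The latter equals the minimal weak upper gradient \cite{AGS1}. It is therefore an $L^2$-limit of upper gradients \cite{HKST}, and $|\nabla f|\le\lip f$ for Lipschitz $f$.

The space is \emph{infinitesimally Hilbertian} if $f\mapsto\int|\nabla f|^2\dd\mm$ is a quadratic form. In that case $|\nabla f|^2$ satisfies the parallelogram identity a.e., the product $\langle\nabla f,\nabla g\rangle$ obeys the usual calculus rules, and Lipschitz functions with compact support are dense in $H^{1,2}$ \cite{AGS2,Gigli}.

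\subsection{Heat flow and evolution variational inequalities}\label{sec:evi}

Let $\X$ be an infinitesimally Hilbertian $\MCP(K,N)$ space. For $\mu\in\Ptwo(\X)$ we put $\Ent(\mu):=\int\rho\log\rho\dd\mm$ if $\mu=\rho\mm$, and $\Ent(\mu):=+\infty$ otherwise. By the volume growth, $\Ent$ is $W_2$-lower semicontinuous with values in $(-\infty,+\infty]$.

Let $\rho\mm\in\Ptwo(\X)$ with $\rho\in L^2$, and let $\rho_t$ be its heat flow. By \cite[Theorem 4.20 and Lemma 6.1]{AGS1}, $\mu_t:=\rho_t\mm$ is a locally absolutely continuous curve in $\Ptwo(\X)$, and
\begin{equation}\label{eq:fisher}
\int_0^T\!\!\int|\nabla\sqrt{\rho_t}|^2\dd\mm\dd t<\infty\qquad\forall T>0 .
\end{equation}

For a locally absolutely continuous curve $(\mu_t)_{t>0}$ and a measure $\nu$ of finite entropy, write $W_t:=W_2(\mu_t,\nu)$ and $\mathfrak s:=s_{K/N}$. Consider the inequalities
\begin{align}
\frac{\mathrm d}{\mathrm dt}\frac{W_t^2}2+K\frac{W_t^2}2&\le\Ent(\nu)-\Ent(\mu_t),\label{eq:eviK}\\
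\frac{\mathrm d}{\mathrm dt}\mathfrak s\Big(\frac{W_t}2\Big)^2+K\mathfrak s\Big(\frac{W_t}2\Big)^2&\le\frac N2\Big(1-e^{(\Ent(\mu_t)-\Ent(\nu))/N}\Big).\label{eq:eviKN}
\end{align}
A curve that satisfies the first (resp.\ the second) for every such $\nu$ and a.e.\ $t$ is an $\mathrm{EVI}_K$ flow (resp.\ an $\mathrm{EVI}_{K,N}$ flow). We use two facts.
\begin{itemize}
\item[(E1)] If $\mathrm{EVI}_K$ flows start from a dense subset of $\Ptwo(\X)$, then they start from every point of $\Ptwo(\X)$, and they depend continuously on the starting point \cite[Section 2]{AGS2}.
\item[(E2)] If an $\mathrm{EVI}_{K,N}$ flow starts from every point of $\Ptwo(\X)$, then $\X$ is $\RCD(K,N)$. This is \cite[Theorem 3.17]{EKS}, together with the equivalence of the reduced and the full condition \cite{CM,Li}.
\end{itemize}

\section{Infinitesimal structure}

In this section $\X$ is a weakly non-collapsed $\MCP(K,N)$ space.

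\subsection{Tangent spaces}

\begin{lemma}\label{lem:lip}
If $f$ is locally Lipschitz, then $|\nabla f|=\lip f$ a.e.
\end{lemma}

\begin{proof}
By locality we may assume that $f$ has compact support. Let $g\in L^2$ be an upper gradient of $f$, and let $y$ be a Lebesgue point of $g$ with $\theta(y)<\infty$. For $a=g(y)$, the right-hand side of \eqref{eq:contr} is $o(r^{N+1})$. The integrand on the left is Lipschitz, and balls of radius $\eta r$ near $y$ have measure at least $c(\eta r)^N$. Hence the integrand is $o(r)$ uniformly on $B_{r/2}(y)$, that is, $\lip f(y)\le g(y)$. Now let $g\to|\nabla f|$ in $L^2$.
\end{proof}

\begin{proposition}\label{prop:tan}
Let $(U,u)$ be a chart of dimension $k$ with $\mm(U)>0$. Then $k=N$, and almost all of $U$ is covered by countably many compact sets on which $u$ is bi-Lipschitz. Moreover, for a.e.\ $y\in U$, as $r\to0^+$:
\begin{enumerate}
\item[(a)] $\displaystyle\sup_{z,z'\in B_r(y)}\big|\,\|u(z)-u(z')\|_y-\sfd(z,z')\big|=o(r)$;
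\item[(b)] for every $R>0$, the image of $r^{-N}\mm|_{B_{Rr}(y)}$ under $(u-u(y))/r$ converges weakly to the restriction of $\theta(y)\Leb_y$ to $\{\|\cdot\|_y<R\}$.
\end{enumerate}
Here $\Leb_y$ is the Lebesgue measure that gives mass $\omega_N$ to the unit ball of $\|\cdot\|_y$.
\end{proposition}

\begin{proof}
\emph{Step 1: the upper bound in (a).} Let $f$ be Lipschitz. For positive rationals $a,s$, consider the set of points $z$ such that $|f-f(z)|\le a\sfd_z$ on $B_s(z)$. Almost every $y$ is a density point of such sets with $a$ arbitrarily close to $\lip f(y)$. By \eqref{eq:dense},
\[
|f(z)-f(z')|\le\lip f(y)\,\sfd(z,z')+o(r)\qquad\text{for }z,z'\in B_r(y).
\]
Applying this to $f=\xi\cdot u$ for all rational $\xi$ gives $\|u(z)-u(z')\|_y\le\sfd(z,z')+o(r)$.

\emph{Step 2: the lower bound in (a).} For positive rationals $a,\delta,R$ let
\[
S(a,\delta,R):=\{z:\ a\le v_R(z),\ \theta(z)\le(1+\delta)a\}.
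\]
Since $\theta<\infty$ a.e., almost every $y$ has the following property: for every $\delta$ there is $a$ such that $y$ belongs to $S(a,\delta,R)$, and is a density point of it, for all small $R$. Fix such a $y$ that also satisfies \eqref{eq:fub}. Fix $\eta\in(0,1)$, and let $\delta$ and then $R$ be small.

Let $r\ll R$, $z\in S(a,\delta,R)\cap B_r(y)$ and $z'\in B_r(y)$. Take a contraction $\Pi$ of $B_R(z)$ to $z$ and put $t:=3r/R$. The law of $\gamma_t$ is concentrated on $B_{3r}(z)$. By \eqref{eq:mcp} and the definition of $S$, it is at most
\[
\frac{(1+\delta)\,\mm}{t^N\mm(B_R(z))}\le(1+\delta)^4\frac{\mm}{\mm(B_{3r}(z))}.
\]
The ball $B_{\eta r}(z')$ fills a proportion at least $c\eta^N$ of $B_{3r}(z)$. So, if $\delta$ is small in terms of $\eta$,
\[
\Pi\big(\gamma_t\in B_{\eta r}(z')\big)\ge1-(1+\delta)^4(1-c\eta^N)\ge c\eta^N/2 .
\]
The endpoint $x=\gamma_1$ of such a geodesic satisfies
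\begin{equation}\label{eq:sep}
\sfd_x(z)=\sfd(z,\gamma_t)+\sfd(\gamma_t,x)\ge\sfd(z,z')+\sfd_x(z')-2\eta r .
\end{equation}
Thus \eqref{eq:sep} holds for a set of points $x\in B_{2R}(y)$ whose measure is bounded below independently of $r,z,z'$. On the other hand, by \eqref{eq:fub},
\[
\sup_{B_r(y)}\big|\sfd_x-\sfd_x(y)-D\sfd_x(y)\cdot(u-u(y))\big|\le\eta r
\]
for all $x\in B_{2R}(y)$ outside a set whose measure tends to $0$ with $r$. For small $r$ some $x$ has both properties. Since $\|D\sfd_x(y)\|^*_y\le1$, we obtain
\[
\|u(z)-u(z')\|_y\ge\sfd(z,z')-4\eta r .
\]
By \eqref{eq:dense}, the restriction $z\in S(a,\delta,R)$ can be removed at the cost of $o(r)$. As $\eta$ is arbitrary, (a) follows.

\emph{Step 3: conclusion.} By (a), for a.e.\ $y\in U$ there is an integer $j$ such that $|u-u(y)|\ge\sfd_y/j$ on $B_{1/j}(y)$. Splitting $U$ according to $j$, and then into small pieces, gives the compact sets $E$ on which $u$ is bi-Lipschitz.

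Since $u_\#(\mm|_U)\ll\Leb^k$, for a.e.\ $y\in E$ the point $u(y)$ is a Lebesgue density point of $u(E)$. Hence every $\xi\in\R^k$ is a limit of $(u(z_r)-u(y))/r$ with $\sfd(z_r,y)=O(r)$. Using the sets $S(a,\delta,R)$ and \eqref{eq:dense} again, we see that
\[
r^{-N}\mm(B_{sr}(z_r))\to\theta(y)\omega_Ns^N\qquad\forall s>0 .
\]
By (a), any weak limit of the measures in (b) therefore gives mass $\theta(y)\omega_Ns^N$ to every $\|\cdot\|_y$-ball of radius $s$ compactly contained in $\{\|\cdot\|_y<R\}$. Its total mass is $\theta(y)\omega_NR^N$. By differentiation of measures in $\R^k$, this forces $k=N$ and identifies the limit.
\end{proof}

\subsection{Two comparison inequalities}

From now until the end of Section \ref{sec:smooth} we also assume that $\X$ is infinitesimally Hilbertian. Apply Lemma \ref{lem:lip} and the parallelogram identity to the functions $\xi\cdot u$ with $\xi$ rational. It follows that $\|\cdot\|_y$ is Euclidean for a.e.\ $y$. We call this Euclidean space $T_y$, and we identify $\nabla f(y)$ with the vector of $T_y$ dual to $Df(y)$. By polarization, $\langle\nabla f,\nabla g\rangle(y)$ is the scalar product of $T_y$.

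\begin{lemma}\label{lem:geo}
Suppose that $\|\cdot\|_y$ is Euclidean and that $c_x$ is differentiable at $y$. Then every geodesic $\gamma$ from $y$ to $x$ satisfies $(u(\gamma_t)-u(y))/t\to-\nabla c_x(y)$ as $t\to0^+$.
\end{lemma}

\begin{proof}
Let $d:=\sfd(x,y)$, and let $w$ be a limit point of $(u(\gamma_t)-u(y))/t$. By the definition of the norm, $|w|\le d$, and $|\nabla c_x(y)|=\lip c_x(y)\le d$. Since $c_x(\gamma_t)=(1-t)^2d^2/2$, we have $\langle\nabla c_x(y),w\rangle=-d^2$. So equality holds in the Cauchy--Schwarz inequality.
\end{proof}

The first inequality below is the Laplacian comparison, see \cite{Gigli,CaMo}. We include the proof because we make no non-branching assumption. The second replaces the bound on $\det\nabla_x\nabla_yc$.

\begin{proposition}\label{prop:comp}
For every $x\in\X$ and every Lipschitz $f\ge0$ with compact support,
\begin{equation}\label{eq:lap}
-\int\langle\nabla f,\nabla c_x\rangle\dd\mm\le\int f\,\big(1+(N-1)\fa(\kappa\sfd_x^2)\big)\dd\mm .
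\end{equation}
For a.e.\ $y\in\X$ and every continuous $F:T_y\to[0,\infty)$,
\begin{equation}\label{eq:log}
\int F(\nabla c_x(y))\,e^{(N-1)\fb(\kappa\sfd^2(x,y))}\dd\mm(x)\le\theta(y)\int_{T_y}F\dd\Leb_y .
\end{equation}
\end{proposition}

\begin{proof}
Contract a ball containing $\supp f$ to $x$. Then \eqref{eq:mcp} is an equality at $t=1$. By Lemma \ref{lem:geo} applied to the reversed geodesics, for $\Pi$-a.e.\ $\gamma$
\[
\frac{f(\gamma_1)-f(\gamma_t)}{1-t}\to\langle\nabla f,\nabla c_x\rangle(\gamma_1)\qquad\text{as }t\to1^-.
\]
Also $\partial_t\varsigma_t(d)|_{t=1}=1+(N-1)\fa(\kappa d^2)$. Differentiating \eqref{eq:mcp} at $t=1$ by dominated convergence gives \eqref{eq:lap}.

Now let $y$ satisfy \eqref{eq:fub} and Proposition \ref{prop:tan}, and contract $A=B_R(y)$ to $y$. By \eqref{eq:mcp},
\[
\mm(A)\int F\Big(\frac{u(y)-u(\gamma_t)}t\Big)\frac{\varsigma_t(\sfd(y,\gamma_1))}{t^N}\dd\Pi
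\le\frac1{t^N}\int_{B_{tR}(y)}F\Big(\frac{u(y)-u}t\Big)\dd\mm .
\]
As $t\to0^+$ we have $t^{-N}\varsigma_t(d)\to e^{(N-1)\fb(\kappa d^2)}$. Use Lemma \ref{lem:geo} and Fatou's lemma on the left, and Proposition \ref{prop:tan}(b) on the right. Then let $R\to\infty$.
\end{proof}

These inequalities provide convenient coordinates. By \eqref{eq:log}, for a.e.\ $y$ the map $x\mapsto\nabla c_x(y)$ sends $\mm$ to an absolutely continuous measure. So for a.e.\ $N$-tuple $(x_1,\dots,x_N)$, the vectors $\nabla c_{x_i}(y)$ form a basis of $T_y$. By Fubini's theorem, one $N$-tuple works for a.e.\ $y$. From now on we take
\[
u:=(c_{x_1},\dots,c_{x_N}).
\]
At a.e.\ $y$, this map differs from an invertible affine function of the old chart by $o(\sfd_y)$. Hence (a) and (b) of Proposition \ref{prop:tan} hold for it. By \eqref{eq:lap} and the Riesz representation theorem, the distributional Laplacian $\mathbf\Delta u^i$ is a Radon measure. Therefore a.e.\ $y$ is a Lebesgue point of all the functions $\langle\nabla u^i,\nabla u^l\rangle$ and satisfies
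\begin{equation}\label{eq:harm}
|\mathbf\Delta u^i|(B_r(y))=O(r^N)\qquad\text{as }r\to0^+.
\end{equation}

\subsection{The logarithmic Sobolev inequality at small scales}

The Euclidean logarithmic Sobolev inequality \cite{Gross} states that, for $h\in H^1(\R^N)$ with compact support,
\begin{equation}\label{eq:gross}
\int h^2\log\frac{h^2}{\int h^2}\le4\int|\nabla h|^2-\Big(N+\frac N2\log4\pi\Big)\int h^2 .
\end{equation}
We transfer it to $\X$ by blow-up. Since $\theta$ is not yet known to be locally bounded, we restrict the entropy to a compact set on which it is.

\begin{proposition}\label{prop:lsi}
Let $E\subset\X$ be a compact set on which $\theta$ is finite and continuous, and let $R\ge1$. For $w\in E$ and $r>0$, let $\eta_r(w)\in[0,\infty]$ be the least number such that
\begin{equation}\label{eq:lsi}
\int_Eg^2\log\frac{g^2}{\int_Eg^2\dd\mm}\dd\mm\le4r^2\!\int_\X|\nabla g|^2\dd\mm+\Big(\eta_r(w)-N-\log\big(\theta(w)(4\pi r^2)^{N/2}\big)\Big)\int_Eg^2\dd\mm
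\end{equation}
for all Lipschitz $g$ with support in $B_{Rr}(w)$. Then the functions $\eta_r$ are Borel, they are uniformly bounded for small $r$, and $\eta_r\to0$ a.e.\ on $E$ as $r\to0^+$.
\end{proposition}

\begin{proof}
For fixed $g$, the condition $\supp g\subset B_{Rr}(w)$ is open in $w$. So $\eta_r$ is lower semicontinuous.

Rescale the distance to $\sfd/r$ and the measure to $\mm_r:=\mm/(\theta(w)r^N)$. In the rest of the proof, balls and gradients refer to the rescaled distance, and constants may depend on $E$ and $R$. We may assume that $g\ge0$ and $\int_Eg^2\dd\mm_r=1$. Then \eqref{eq:lsi} reads
\begin{equation}\label{eq:lsi2}
\int_Eg^2\log g^2\dd\mm_r\le4\int|\nabla g|^2\dd\mm_r-N-\frac N2\log4\pi+\eta_r(w).
\end{equation}

\emph{Step 1: uniform bounds.} For $y\in E$ and $s\le1/r$ we have $cs^N\le\mm_r(B_s(y))\le Cs^N$. Consequently $\mm_r(E\cap B_s(z))\le Cs^N$ for every $z\in\X$ and $s\le1/(2r)$. Let $1\le a<N/(N-1)$, and consider the kernel $\sfd(y,z)^{1-N}1_{\{\sfd(y,z)<s\}}$ on $E\times\X$. By these volume bounds, its $a$-th power has integral at most $Cs^{N-a(N-1)}$ in each variable separately.

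Let $g^s(y)$ be the mean of $g$ on $B_s(y)$. By \eqref{eq:riesz}, Lemma \ref{lem:lip} and Young's inequality with $a=1$,
\begin{equation}\label{eq:avg}
\|g-g^s\|_{L^2(E)}\le Cs\|\nabla g\|_{L^2}\qquad\forall s\in(0,1).
\end{equation}
Next, there is a fixed $s$ such that $g$ vanishes on at least half of $B_s(y)$ for every $y\in E$. For this $s$, \eqref{eq:riesz} gives $g(y)\le C\int_{B_s(y)}|\nabla g|\sfd_y^{1-N}\dd\mm_r$. Young's inequality with $a$ slightly larger than $1$ then yields an exponent $q>2$ such that
\begin{equation}\label{eq:sob}
\|g\|_{L^q(E)}\le C\|\nabla g\|_{L^2}.
\end{equation}
By Jensen's inequality,
\[
\int_Eg^2\log g^2\dd\mm_r\le\frac2{q-2}\log\int_Eg^q\dd\mm_r\le C+C\log\|\nabla g\|_{L^2}.
\]
So $\eta_r\le C$. The same estimate shows that every $g$ that violates \eqref{eq:lsi2} with $0$ in place of $\eta_r(w)$ has $\|\nabla g\|_{L^2}\le C$.

\emph{Step 2: blow-up.} Let $w$ be a density point of $E$ and a Lebesgue point of the functions $\langle\nabla u^i,\nabla u^l\rangle$. Assume also that Proposition \ref{prop:tan} and \eqref{eq:harm} hold at $w$. After a linear change of $u$, we have $\langle\nabla u^i,\nabla u^l\rangle(w)=\delta_{il}$.

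Suppose that there are $\eta>0$, $r_j\to0$ and functions $g_j$ that violate \eqref{eq:lsi2} with $\eta$ in place of $\eta_{r_j}(w)$. Put $\mm_j:=\mm_{r_j}$ and $u_j:=(u-u(w))/r_j$. By Step 1 we may assume that $\int|\nabla g_j|^2\dd\mm_j$ converges to a finite limit $D$.

Fix $M>1$ and let $h_j:=\min(g_j,M)$. By Proposition \ref{prop:tan}(b), along a subsequence $(u_j)_\#(h_j\mm_j)$ converges weakly to $h\Leb^N$, where $0\le h\le M$ and $h$ has compact support. By (a) and (b), $h_j^s(y_j)\to h^s(\xi)$ whenever $y_j$ stays at bounded distance from $w$ and $u_j(y_j)\to\xi$. Hence $\int\Psi(h_j^s)\dd\mm_j\to\int\Psi(h^s)$ for every continuous $\Psi$ with $\Psi(0)=0$. We also have $\mm_j(B_{R+1}(w)\setminus E)\to0$. Using \eqref{eq:avg} for $h_j$ and letting $s\to0$, we conclude that
\begin{equation}\label{eq:Psi}
\int_E\Psi(h_j)\dd\mm_j\to\int_{\R^N}\Psi(h).
\end{equation}

Let $\psi\in C_c^\infty(\R^N;\R^N)$. The functions $h_j\psi_i(u_j)$ are uniformly bounded and supported in $B_R(w)$. So \eqref{eq:harm} gives, after scaling,
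\[
\int\big\langle\nabla\big(h_j\psi_i(u_j)\big),\nabla u_j^i\big\rangle\dd\mm_j=O(r_j).
\]
Expand the gradient and sum over $i$. Since $\langle\nabla u_j^i,\nabla u_j^l\rangle\to\delta_{il}$ in $L^1(B_R(w),\mm_j)$, we find
\[
\int_{\R^N}h\,\mathrm{div}\,\psi=-\lim_j\int\Big\langle\nabla h_j,\sum_i\psi_i(u_j)\nabla u_j^i\Big\rangle\dd\mm_j\le\sqrt D\,\|\psi\|_{L^2(\R^N)}.
\]
Thus $h\in H^1(\R^N)$ and $\int|\nabla h|^2\le D$.

By \eqref{eq:sob}, replacing $g_j$ with $h_j$ changes $\int_Eg_j^2\dd\mm_j$ and $\int_Eg_j^2\log g_j^2\dd\mm_j$ by amounts that tend to $0$ as $M\to\infty$, uniformly in $j$. For large $M$, \eqref{eq:Psi} and \eqref{eq:gross} therefore contradict the choice of $g_j$.
\end{proof}

\section{Smoothing of the transport by a Gaussian kernel}\label{sec:smooth}

\subsection{The metrics $g_\eps$ and integration by parts}

Let $\nu=\rho_0\mm$ be a probability measure with bounded density and compact support. Let $\mu=\rho\mm$ be a probability measure with $\rho=h^2$, where $h$ is Lipschitz with compact support. For $\eps>0$, the Schr\"odinger system with the continuous cost $c_x(y)$ has a solution (see e.g.\ \cite{DG}). That is, there are continuous functions $\alpha_\eps,\phi_\eps$ on $\X$ such that
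\begin{equation}\label{eq:sch}
e^{-\phi_\eps(y)/\eps}=\int e^{(\alpha_\eps(x)-c_x(y))/\eps}\dd\nu(x),\qquad
e^{-\alpha_\eps(x)/\eps}=\int e^{(\phi_\eps(y)-c_x(y))/\eps}\dd\mu(y).
\end{equation}
These formulas show that $\alpha_\eps$ and $\phi_\eps$ are Lipschitz on bounded sets, uniformly in $\eps$. Put
\[
k_\eps(x,y):=\rho_0(x)e^{(\alpha_\eps(x)+\phi_\eps(y)-c_x(y))/\eps},\qquad \pl_\eps:=k_\eps(x,y)\rho(y)\,\mm\otimes\mm .
\]
Then $k_\eps(\cdot,y)$ is a probability density for every $y$, and $\pl_\eps$ has marginals $\nu$ and $\mu$.

\begin{definition}
The \emph{smoothing metric} $g_\eps$ is the pull-back of the flat metric of $L^2(\mm)$ under the map $y\mapsto\sqrt{k_\eps(\cdot,y)}$:
\[
g_\eps:=\int\mathrm d_y\sqrt{k_\eps(x,\cdot)}\otimes\mathrm d_y\sqrt{k_\eps(x,\cdot)}\dd\mm(x).
\]
We set $\mathcal I_\eps:=4\eps\int\tr g_\eps\dd\mu$.
\end{definition}

Let $V(x,y):=\nabla c_x(y)-\nabla\phi_\eps(y)\in T_y$. At points $y$ as in \eqref{eq:fub}, the first equation in \eqref{eq:sch} can be differentiated under the integral sign. We obtain
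\begin{equation}\label{eq:V}
\nabla_yk_\eps=-\frac{k_\eps V}\eps,\qquad \int V(x,y)k_\eps(x,y)\dd\mm(x)=0,\qquad \mathcal I_\eps=\frac1\eps\int|V|^2\dd\pl_\eps .
\end{equation}

\begin{proposition}\label{prop:upper}
For every $\eps>0$,
\[
\mathcal I_\eps\le\int\big(1+(N-1)\fa(\kappa\sfd^2)\big)\dd\pl_\eps+\int\langle\nabla\phi_\eps,\nabla\rho\rangle\dd\mm .
\]
In particular $\mathcal I_\eps$ is bounded as $\eps\to0^+$.
\end{proposition}

\begin{proof}
All gradients are taken in $y$. By \eqref{eq:V},
\begin{align*}
\mathcal I_\eps&=\frac1\eps\int\langle V,\nabla c_x\rangle\dd\pl_\eps=-\iint\rho\,\langle\nabla k_\eps,\nabla c_x\rangle\dd\mm\dd\mm\\
&=-\iint\langle\nabla(\rho k_\eps),\nabla c_x\rangle\dd\mm\dd\mm+\int\langle\nabla\rho,\nabla\phi_\eps\rangle\dd\mm .
\end{align*}
For each $x$, apply \eqref{eq:lap} with $f=\rho\,k_\eps(x,\cdot)$.
\end{proof}

\subsection{Asymptotic behaviour as $\eps\to0^+$}

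\begin{proposition}\label{prop:lower}
Suppose that $\mathcal I_\eps\to\mathcal I$ and $\pl_\eps\rightharpoonup\pl$ along a sequence $\eps\to0^+$. Then
\[
\mathcal I\ge Ne^{A/N},\qquad\text{where}\quad A:=\Ent(\mu)-\Ent(\nu)+(N-1)\int\fb(\kappa\sfd^2)\dd\pl .
\]
\end{proposition}

\begin{proof}
Fix $\sigma>0$, $R\ge1$ and a compact set $E\subset\supp\mu$ on which $\theta$ is finite and continuous. By Lusin's theorem, $\mu(E)$ can be taken arbitrarily close to $1$. Put $r^2:=\sigma\eps/2$ and $\Lambda:=(N-1)\fb(\kappa\sfd^2)$. In the proof, $o(1)$ refers to $\eps\to0^+$ with $\sigma,R,E$ fixed.

\emph{Step 1: localization.} For $w\in\X$ let
\[
\zeta_w:=\Big(1-\frac{2\sfd_w}{Rr}\Big)_+,\qquad \chi_w(y):=\zeta_w(y)\Big(\int\zeta_{w'}(y)^2\dd\mm(w')\Big)^{-1/2}.
\]
The function $\chi_w$ is Lipschitz and supported in $B_{Rr}(w)$. By doubling, for small $r$,
\begin{equation}\label{eq:chi}
\int\chi_w(y)^2\dd\mm(w)=1,\qquad \int\lip\chi_w(y)^2\dd\mm(w)\le\frac C{R^2r^2},\qquad \int\chi_w^2\dd\mm\le C,
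\end{equation}
with $C$ depending only on $K$ and $N$. Put
\[
\beta(y):=1_E(y)\int_E\chi_w(y)^2\dd\mm(w)\in[0,1].
\]
Then $\beta\to1$ at the density points of $E$. Let $q(x,y):=\beta(y)\rho(y)k_\eps(x,y)$. The marginals of $q$ are $\beta\rho$ and a function $\rho_0'\le\rho_0$. Its total mass is $M_\eps:=\int\beta\rho\dd\mm=\mu(E)+o(1)$.

\emph{Step 2: the law of $y$ given $x$.} Let $f_x:=h\sqrt{k_\eps(x,\cdot)}$, so that $\nabla f_x=\sqrt{k_\eps}\,(\nabla h-hV/2\eps)$. By \eqref{eq:V} the mixed term integrates to zero, and
\[
4r^2\iint|\nabla f_x|^2\dd\mm\dd\mm=4r^2\int|\nabla h|^2\dd\mm+\frac\sigma2\mathcal I_\eps=\frac\sigma2\mathcal I+o(1).
\]
By \eqref{eq:chi} and Minkowski's inequality,
\begin{equation}\label{eq:ims}
4r^2\iiint|\nabla(\chi_wf_x)|^2(y)\dd\mm(y)\dd\mm(w)\dd\mm(x)\le\Big(\sqrt{\sigma\mathcal I/2}+\frac CR\Big)^2+o(1).
\end{equation}

Apply \eqref{eq:lsi} to $g=\chi_wf_x$, and integrate over $w\in E$ and $x\in\X$. Let $m(x,w):=\int_E\chi_w^2f_x^2\dd\mm$. For $y\in E$ we have
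\[
\int_E\chi_w(y)^2f_x(y)^2\dd\mm(w)=q(x,y),\qquad\int_Em(x,w)\dd\mm(w)=\rho_0'(x).
\]
The function $(a,b)\mapsto a\log(a/b)$ is convex and $1$-homogeneous. So, by Jensen's inequality in $w$, the integrated left-hand side is at least $\iint q\log(q/\rho_0')$.

On the right-hand side, $\int m(x,w)\dd\mm(x)=\int_E\chi_w^2\rho\dd\mm$ is bounded uniformly in $w$ and $\eps$. Hence the contribution of $\eta_r(w)$ is $o(1)$, by Proposition \ref{prop:lsi} and dominated convergence. Since $\log\theta$ is uniformly continuous on $E$, we may replace $\theta(w)$ by $\theta(y)$ at the cost of $o(1)$. Using \eqref{eq:ims} and $4\pi r^2=2\pi\sigma\eps$, we arrive at
\begin{equation}\label{eq:up}
\begin{split}
\iint q\log q\le{}&\int\rho_0'\log\rho_0'+\Big(\sqrt{\sigma\mathcal I/2}+\frac CR\Big)^2-\int\beta\rho\log\theta\\
&-M_\eps\Big(N+\frac N2\log(2\pi\sigma\eps)\Big)+o(1),
\end{split}
\end{equation}
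where integrals are taken with respect to $\mm$.

\emph{Step 3: the law of $x$ given $y$.} Apply \eqref{eq:log} with $F(\xi)=\exp(-\sigma|\xi-\nabla\phi_\eps(y)|^2/2\eps)$. For a.e.\ $y$ this gives
\[
\int e^{\Lambda-\sigma|V|^2/2\eps}\dd\mm(x)\le\theta(y)\Big(\frac{2\pi\eps}\sigma\Big)^{N/2}.
\]
Since $k_\eps(\cdot,y)$ is a probability density, Jensen's inequality yields
\[
\int k_\eps\log k_\eps\dd\mm(x)\ge\int\Big(\Lambda-\frac{\sigma|V|^2}{2\eps}\Big)k_\eps\dd\mm(x)-\log\theta(y)-\frac N2\log\frac{2\pi\eps}\sigma .
\]
Multiply by $\beta\rho$ and integrate in $y$. As $\beta\le1$, we get
\begin{equation}\label{eq:low}
\iint q\log q\ge\int\beta\rho\log(\beta\rho)+\iint q\Lambda-\frac\sigma2\mathcal I_\eps-\int\beta\rho\log\theta-M_\eps\frac N2\log\frac{2\pi\eps}\sigma .
\end{equation}

\emph{Step 4: conclusion.} Compare \eqref{eq:up} and \eqref{eq:low}. The terms containing $\theta$ cancel, and so do the terms containing $\log\eps$. What remains is
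\[
\int\beta\rho\log(\beta\rho)-\int\rho_0'\log\rho_0'+\iint q\Lambda\le\frac\sigma2\mathcal I+\Big(\sqrt{\sigma\mathcal I/2}+\frac CR\Big)^2-M_\eps N(1+\log\sigma)+o(1).
\]
The functions $\rho,\rho_0$ are bounded and compactly supported, and $\Lambda$ is bounded on $\supp\nu\times\supp\mu$. The differences $\rho-\beta\rho$, $\rho_0-\rho_0'$ and $\rho k_\eps-q$ are non-negative and have integral $1-M_\eps$. Thus, as $\eps\to0^+$, the left-hand side differs from $A$ by an error that vanishes as $\mu(E)\to1$.

Let $\eps\to0^+$, then $R\to\infty$, and then $\mu(E)\to1$. We obtain
\[
A\le\sigma\mathcal I-N(1+\log\sigma).
\]
The choice $\sigma=e^{-A/N}$ gives the claim.
\end{proof}

\section{Proof of the main results}

Fix a point $o\in\X$. We say that a locally Lipschitz function $\phi$ with $\lip\phi\le C(1+\sfd_o)$ is a \emph{potential} for the pair $(\mu,\nu)$ if
\begin{equation}\label{eq:pot}
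\tfrac12W_2^2(\mu',\nu)\ge\tfrac12W_2^2(\mu,\nu)+\int\phi\dd(\mu'-\mu)\qquad\forall\mu'\in\Ptwo(\X).
\end{equation}
Propositions \ref{prop:upper} and \ref{prop:lower} combine to give the following integrated form of \eqref{eq:smooth}.

\begin{theorem}\label{thm:key}
Let $\X$ be a weakly non-collapsed, infinitesimally Hilbertian $\MCP(K,N)$ space. Let $\nu$ be a probability measure with bounded density and compact support. Let $\mu=\rho\mm\in\Ptwo(\X)$ with $\sqrt\rho\in H^{1,2}$, and put $z:=KW_2^2(\mu,\nu)/N$. Then there is a potential $\phi$ for $(\mu,\nu)$ such that
\begin{equation}\label{eq:key}
-\int\langle\nabla\phi,\nabla\rho\rangle\dd\mm\le N\fa(z)-N\exp\Big(\fb(z)+\frac{\Ent(\mu)-\Ent(\nu)}N\Big).
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $\mu$ is as in Section \ref{sec:smooth}, and normalize $\phi_\eps(o)=0$. Along a sequence $\eps\to0^+$ we have $\mathcal I_\eps\to\mathcal I$, $\pl_\eps\rightharpoonup\pl$, and $\alpha_\eps\to\alpha$, $\phi_\eps\to\phi$ locally uniformly. By \eqref{eq:sch},
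\[
\phi(y)=\min_{x\in\supp\nu}\big(c_x(y)-\alpha(x)\big).
\]
So $\lip\phi\le C(1+\sfd_o)$, with $C$ depending only on $\supp\nu$ and $o$. For every $\delta>0$,
\[
\pl_\eps\big(\{c_x(y)-\alpha_\eps(x)-\phi_\eps(y)\ge\delta\}\big)\le e^{-\delta/\eps}.
\]
Hence $\pl$ is concentrated on $\{\alpha(x)+\phi(y)=c_x(y)\}$. It follows that $\pl$ is an optimal plan and that $\phi$ satisfies \eqref{eq:pot}.

The gradients $\nabla\phi_\eps$ converge to $\nabla\phi$ weakly in $L^2_{loc}$. Propositions \ref{prop:upper} and \ref{prop:lower} thus give
\[
-\int\langle\nabla\phi,\nabla\rho\rangle\dd\mm\le\int\big(1+(N-1)\fa(\kappa\sfd^2)\big)\dd\pl-Ne^{A/N}.
\]
We have $\fa(0)=1$, $\fb(0)=0$ and $\frac{N-1}N\int\kappa\sfd^2\dd\pl=z$. By the concavity of $\fa$ and the convexity of $\fb$,
\[
\int\big(1+(N-1)\fa(\kappa\sfd^2)\big)\dd\pl\le N\fa(z),\qquad (N-1)\int\fb(\kappa\sfd^2)\dd\pl\ge N\fb(z).
\]
This proves \eqref{eq:key} in the first case.

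In general, let $h:=\sqrt\rho$. By cut-off and density, there are Lipschitz functions $h_j$ with compact support and $\|h_j\|_{L^2}=1$ such that $h_j\to h$ in $H^{1,2}$ and $\sfd_oh_j\to\sfd_oh$ in $L^2$. Then $\mu_j:=h_j^2\mm\to\mu$ in $\Ptwo(\X)$, and
\[
(1+\sfd_o)\nabla h_j^2\to(1+\sfd_o)\nabla\rho\qquad\text{in }L^1 .
\]
The potentials $\phi_j$ found above satisfy $\phi_j(o)=0$ and $\lip\phi_j\le C(1+\sfd_o)$, uniformly in $j$. A subsequence converges locally uniformly to a function $\phi$, and \eqref{eq:pot} passes to the limit. The vector fields $\nabla\phi_j/(1+\sfd_o)$ converge weakly$^*$ in $L^\infty$, so the left-hand side of \eqref{eq:key} converges. The lower semicontinuity of $\Ent$ takes care of the right-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
Apply Proposition \ref{prop:tan} to the charts of Theorem \ref{thm:cheeger}. Properties (a) and (b) say that $(\X,\sfd/r,r^{-N}\mm,y)$ converges to $(\R^N,\|\cdot\|_y,\theta(y)\Leb_y,0)$ in the pointed measured Gromov--Hausdorff sense.
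\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We saw before Lemma \ref{lem:geo} that (i) makes $\|\cdot\|_y$ Euclidean a.e. So (i) implies (ii). Conversely, (ii) and Theorem \ref{thm:rect} imply that $\|\cdot\|_y$ is Euclidean a.e. Then $f\mapsto\int(\lip f)^2\dd\mm$ is a quadratic form on Lipschitz functions, and so is its relaxation. This is (i). By definition, (iii) implies (i). It remains to show that (i) implies (iii).

Let $\mu_t=\rho_t\mm$ be the heat flow of an element of $\Ptwo(\X)$ with density in $L^2$. Let $\nu$ be as in Theorem \ref{thm:key}. By \eqref{eq:fisher} and the Cauchy--Schwarz inequality, $t\mapsto(1+\sfd_o)\nabla\rho_t$ is locally integrable as a map into the space of $L^1$ vector fields. Let $\phi$ be locally Lipschitz with $\lip\phi\le C(1+\sfd_o)$. Testing the heat equation with cut-offs of $\phi$ and using dominated convergence, we get
\[
\int\phi\dd(\mu_s-\mu_t)=-\int_t^s\!\!\int\langle\nabla\phi,\nabla\rho_\tau\rangle\dd\mm\dd\tau .
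\]

Almost every $t$ is a Lebesgue point of the above map, is a point of differentiability of $W_t^2$, and satisfies $\sqrt{\rho_t}\in H^{1,2}$. Fix such a $t$, and let $\phi$ be the potential for $(\mu_t,\nu)$ given by Theorem \ref{thm:key}. By \eqref{eq:pot}, the function $s\mapsto\frac12W_s^2-\int\phi\dd\mu_s$ has a minimum at $s=t$. Therefore, with $z=KW_t^2/N$,
\begin{equation}\label{eq:final}
\frac{\mathrm d}{\mathrm dt}\frac{W_t^2}2=-\int\langle\nabla\phi,\nabla\rho_t\rangle\dd\mm\le N\fa(z)-Ne^{\fb(z)}e^{(\Ent(\mu_t)-\Ent(\nu))/N}.
\end{equation}
By \eqref{eq:ab} and $e^x\ge1+x$, this implies \eqref{eq:eviK}. It is also equivalent to \eqref{eq:eviKN}, because of the identities
\begin{gather*}
\fa(z)=\frac{W_t\,\mathfrak s'(W_t)}{\mathfrak s(W_t)},\qquad e^{\fb(z)}=\frac{W_t}{\mathfrak s(W_t)},\\
\frac{\mathrm d}{\mathrm dt}\mathfrak s\Big(\frac{W_t}2\Big)^2=\frac{\mathfrak s(W_t)}{2W_t}\frac{\mathrm d}{\mathrm dt}\frac{W_t^2}2,\qquad K\mathfrak s\Big(\frac{W_t}2\Big)^2=\frac N2\big(1-\mathfrak s'(W_t)\big).
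\end{gather*}

Multiply \eqref{eq:eviK} and \eqref{eq:eviKN} by $e^{Kt}$ and integrate over a time interval. Every $\nu\in\Ptwo(\X)$ of finite entropy is a limit, in $W_2$ and in entropy, of its normalized truncations. These have bounded density and compact support. So both integrated inequalities hold for every $\nu$ of finite entropy.

By (E1), the heat flow extends by continuity to an $\mathrm{EVI}_K$ flow from every point of $\Ptwo(\X)$. The integrated form of \eqref{eq:eviKN} passes to this extension, by the lower semicontinuity of $\Ent$ and Fatou's lemma. Hence (E2) shows that $\X$ is $\RCD(K,N)$.

Finally, an $\RCD(K,N)$ space with $\theta<\infty$ on a set of positive measure has $\mm=c\haus^N$, by \cite[Theorem 1.3]{BGHZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alex}]
In both cases $\haus^n$ is locally finite, and the tangent cone is Euclidean $\haus^n$-a.e.\ (see \cite{BGP} for Alexandrov spaces). If the space is $\MCP(K,n)$, it is therefore weakly non-collapsed and satisfies (ii) of Theorem \ref{thm:main}. The converse holds because $\CD(K,n)$ implies $\MCP(K,n)$ \cite{Rajala}.
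\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By Theorem \ref{thm:main} the space is $\RCD(0,N)$, so Gigli's splitting theorem \cite{GigliSplit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cd}]
A $\CD(K,N)$ space is $\MCP(K,N)$ \cite{Rajala}, so Theorem \ref{thm:rect} applies.
\end{proof}

\end{document}
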